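# Theta-free graphs: an explicit exponential threshold and a square-root law

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\theta_{k,t}$ consist of two vertices joined by $t$ internally disjoint paths of length $k$. Faudree and Simonovits proved that $\mathrm{ex}(n,\theta_{k,t})=O_{k,t}(n^{1+1/k})$. Conlon [C] proved a matching lower bound when $t$ is sufficiently large in terms of $k$. The best quantitative results I know, recalled without access to the literature, are as follows.

**How large must $t$ be?** For $k=2,3,5$, the value $t=2$ suffices (Klein, Benson, Singleton). For $k=4$, the value $t=3$ suffices (Verstraëte–Williford). For general $k$, Conlon's construction is random and its threshold is unspecified. He suggested heuristically that $k^{O(k^2)}$ might suffice, and I know no better general bound.

**How does the extremal number grow with $t$?** Bukh and Tait [BT] proved the upper bound $O_k(t^{1-1/k}n^{1+1/k})$ and showed that it is tight for odd $k$ and large $t$. For even $k$ their lower bound is $\Omega_k(t^{1/k}n^{1+1/k})$, and they left the gap open. For $\theta_{k,2}=C_{2k}$, the best upper bound for large $k$ is $O(\sqrt{k\log k})\,n^{1+1/k}$, due to He, improving on Bukh and Jiang.

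We make progress on both questions. The main result is the following.

**Theorem 1.** For every $k\ge2$ there are explicit $n$-vertex graphs with $(\frac12-o(1))n^{1+1/k}$ edges in which any two vertices are joined by at most $2^{\lfloor k/2\rfloor}$ paths of length $k$. Hence
$$\mathrm{ex}(n,\theta_{k,t})=\Theta_{k,t}(n^{1+1/k})\qquad\text{for every }t>2^{\lfloor k/2\rfloor}.$$

For example, this determines the order of magnitude for $\theta_{6,9}$ and $\theta_{7,9}$.

**Theorem 2.** For every even $k\ge4$ there is $\varepsilon>0$ such that
$$\mathrm{ex}(n,\theta_{k,t})\le5\sqrt{kt}\;n^{1+1/k}\qquad\text{whenever }2\le t\le n^\varepsilon .$$

Thus the Bukh–Tait upper bound is not tight for any even $k\ge4$. The case $t=2$ removes the logarithm from He's bound for even $k$.

**Theorem 3.** Let $k\ge4$ be even.

(a) If $n\ge n_0(k)$ and $\log n\le t\le n^{1/(3k)}$, then $\mathrm{ex}(n,\theta_{k,t})=\Omega_k(\sqrt t\,n^{1+1/k})$.

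(b) If $t>2^{k/2}$ and $n\ge n_0(k,t)$, then $\mathrm{ex}(n,\theta_{k,t})=\Omega_k(t^{2(k-1)/k^2}n^{1+1/k})$.

So for even $k$ the order is exactly $\sqrt t\,n^{1+1/k}$ when $\log n\le t\le n^\varepsilon$. For fixed $t$ a gap remains, but the range for the exponent of $t$ shrinks from $[1/k,\,1-1/k]$ to $[2(k-1)/k^2,\,1/2]$.

## 2. Proof of Theorem 1

We use a finite quotient of a free product of matrix groups, in the tradition of Margulis and Morgenstern. Bounding the number of solutions by excluding solutions at infinity is in the spirit of Kollár, Rónyai and Szabó.

### The graph

Put $h=\lceil k/2\rceil$, $s=\lfloor k/2\rfloor$ and $m=s+1$. Then $m-h\in\{0,1\}$ and $h+m=k+1$. Let $q$ be a large odd prime, and fix nonzero $z_1,\dots,z_m\in\mathbb F_q$ with distinct squares. Let
$$\Omega=(\mathbb F_q^2\setminus\{0\})^h\times\mathbb P^1(\mathbb F_q)^{m-h},\qquad |\Omega|=(1+o(1))q^{k+1}.$$
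Write the coordinates of $x\in\Omega$ as columns $x_i=(u_i,v_i)^T$. The group $SL_2(\mathbb F_q[z])$ acts on $\Omega$ by $(\Phi x)_i=\Phi(z_i)x_i$. Consider the subgroups
$$U=\left\{\begin{pmatrix}1&az\\0&1\end{pmatrix}:a\in\mathbb F_q\right\},\qquad 
L=\left\{\begin{pmatrix}1&0\\az&1\end{pmatrix}:a\in\mathbb F_q\right\}.$$
The degree of a polynomial matrix or vector is the largest degree of an entry. An alternating product of $r\ge1$ nonidentity elements of $U$ and $L$ has degree exactly $r$. Hence $U$ and $L$ generate their free product.

Call $x\in\Omega$ *general* if, for every nonempty $I\subseteq[m]$, the two $|I|\times|I|$ matrices with respective rows
$$(u_i,\ z_iv_i,\ z_i^2u_i,\ z_i^3v_i,\dots)\quad\text{and}\quad(v_i,\ z_iu_i,\ z_i^2v_i,\ z_i^3u_i,\dots),\qquad i\in I,$$
are nonsingular. In particular, a general point has all $u_i,v_i\neq0$.

Each of these determinants is a nonzero polynomial in $x$. For the first, take $x_i=(1,0)^T$ for $\lceil |I|/2\rceil$ indices and $x_i=(0,1)^T$ for the rest. Up to permuting and rescaling, this gives two Vandermonde blocks in the $z_i^2$. The second is symmetric. So all but an $O_k(1/q)$ fraction of the points are general.

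A *parity row* is a nonzero row $\rho\in\overline{\mathbb F}_q[z]^2$ with one entry an even polynomial and the other an odd polynomial. Its coefficient vector cannot lie in the kernel of a nonsingular matrix above. Thus, for general $x$,
$$\#\{i:\rho(z_i)x_i=0\}\le\deg\rho. \tag{1}$$

Define a bipartite graph $H$. Its vertices are the $U$-orbits and the $L$-orbits that contain a general point. Each general point $x$ is an edge joining $Ux$ to $Lx$. The first coordinate shows that these orbits have size $q$ and meet only in $x$. So $H$ is simple, has at most $(1+o(1))q^k$ vertices on each side, and has $(1+o(1))q^{k+1}$ edges.

### Paths solve a system of $s$ quadratic equations

Fix two vertices of $H$, and general points $x$ and $y$ in the respective orbits. A path from the first to the second, with edges $e_1,\dots,e_k$, gives a matrix
$$\Phi=T_k\cdots T_0,\qquad e_1=T_0x,\quad e_{i+1}=T_ie_i,\quad y=T_ke_k.$$
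The $T_i$ lie alternately in $U$ and $L$, in an order fixed by the first vertex, and $T_1,\dots,T_{k-1}$ are not the identity. By uniqueness of reduced words in a free product, $\Phi$ determines the path. It therefore suffices to count these matrices.

Work over $\overline{\mathbb F}_q$. Every such $\Phi$ belongs to the vector space $\mathcal M$ of polynomial matrices with the following properties:

- the diagonal entries are even and the off-diagonal entries are odd;
- the degree is at most $k+1$;
- the coefficient of $z^{k+1}$ is a multiple of a fixed matrix unit, namely the appropriate alternating product of $E_{12}$ and $E_{21}$.

The determinant of any member of $\mathcal M$ is even and has no $z^{2k+2}$ term. So it is a polynomial of degree at most $k$ in $z^2$.

The adjugate of a $2\times2$ matrix is linear in its entries. Since $\det\Phi=1$ and $\Phi x=y$, our matrices lie in the affine subspace $V\subseteq\mathcal M$ defined by
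$$\Phi(0)=\mathrm{Id},\qquad \Phi(z_i)x_i=y_i,\qquad \operatorname{adj}(\Phi(z_i))\,y_i=x_i\qquad(i\le h),$$
together with $\det(\Phi(z_m)x_m,\,y_m)=0$ if $m>h$. We may assume $V\ne\emptyset$. Let $V_0$ be its direction space.

Choose $\zeta_1,\dots,\zeta_s$ so that the $k+1$ values $0,z_1^2,\dots,z_h^2,\zeta_1^2,\dots,\zeta_s^2$ are distinct. Our matrices satisfy
$$\det\Phi(\zeta_j)=1\qquad(1\le j\le s). \tag{2}$$

**Lemma 4.** If $\Psi\in V_0$ and $\det\Psi(\zeta_j)=0$ for all $j$, then $\Psi=0$.

*Proof.* We have $\Psi(0)=0$ and $\Psi(z_i)x_i=0$ for $i\le h$. So $\det\Psi$ vanishes at $k+1$ values of $z^2$, and is therefore identically zero.

Suppose $\Psi\ne0$. Then $\Psi=f\sigma\rho$, where $f$ is a polynomial, $\sigma$ is a column with coprime entries, and $\rho$ is a row with coprime entries. The factors are unique up to scalars, and
$$\deg f+\deg\sigma+\deg\rho=\deg\Psi\le k+1. \tag{3}$$

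With $J=\operatorname{diag}(1,-1)$ we have $\Psi(-z)=J\Psi(z)J$. By uniqueness of the factors, $f$ is even or odd, and both $\rho$ and $\sigma^\perp=(\sigma_2,-\sigma_1)$ are parity rows. Neither $\rho$ nor $\sigma$ vanishes at any point, so $f(0)=0$.

Each $i\in[m]$ falls into one of three cases.

- If $f(z_i)=0$, then $f$ has the two roots $\pm z_i$.
- If $f(z_i)\neq0$ and $i\le h$, the equations $\Psi(z_i)x_i=0$ and $\operatorname{adj}(\Psi(z_i))y_i=0$ give both $\rho(z_i)x_i=0$ and $\sigma^\perp(z_i)y_i=0$.
- If $f(z_i)\ne0$ and $i>h$, the equation $\det(\Psi(z_i)x_i,y_i)=0$ gives at least one of these two equalities.

Apply (1) to $\rho,x$ and to $\sigma^\perp,y$, and count the roots of $f$, including $0$. The left side of (3) is then at least $1+2h+(m-h)=k+2$, a contradiction. ∎

Homogenise the equations (2) to degree two on the projective closure of $V$. By Lemma 4, their common zero set misses the hyperplane at infinity. A projective variety of positive dimension meets every hyperplane, so this zero set is finite. By Bézout's inequality it has at most $2^s$ points. Thus any two vertices of $H$ are joined by at most $2^s$ paths of length $k$.

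### The constant $1/2$

The involution $\tau$ that swaps $u_i$ and $v_i$ for all $i$ preserves general points and exchanges the two sides of $H$. Define $G$ on one side of $H$ by joining distinct $X,Y$ whenever $X$ is adjacent to $\tau Y$ in $H$. Then $G$ has at most $(1+o(1))q^k$ vertices and $(\frac12-o(1))q^{k+1}$ edges.

A path $X_0X_1X_2\cdots$ in $G$ lifts to the path $X_0,\tau X_1,X_2,\dots$ in $H$, so the bound $2^s$ also holds in $G$. Choose a suitable prime $q=(1-o(1))n^{1/k}$ and add isolated vertices. This proves Theorem 1. ∎

## 3. Proof of Theorem 2

We show that, for even $k$, a typical path of length $3\le j<k$ has no internally disjoint alternative of the same length. This strongly restricts how paths of length $k$ can overlap.

### 3.1 Setup

If the theorem fails, there is a sequence of counterexamples with $n\to\infty$ and $t=n^{o(1)}$.

We use the Erdős–Simonovits regularisation lemma in the form of Jiang and Seiver [JS]. For $c\ge1$ and $n\ge n_0(k)$, an $n$-vertex graph with at least $cn^{1+1/k}$ edges has a subgraph with $n'\ge n^{\Omega_k(1)}$ vertices, at least $\frac25c\,n'^{1+1/k}$ edges, and maximum degree at most $O_k(1)$ times its minimum degree.

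Apply this, and then pass to a subgraph whose minimum degree is at least half the resulting average degree. We obtain $\theta_{k,t}$-free graphs $G$ with $N$ vertices and minimum degree $d\to\infty$ such that
$$d\ge2\sqrt{kt}\,N^{1/k},\qquad \Delta(G)=O_k(d),\qquad t=d^{o(1)}. \tag{4}$$

For distinct $x,y$, let $Z(x,y)$ be the set of internal vertices of a maximal family of internally disjoint $k$-paths from $x$ to $y$. Then $|Z(x,y)|<kt$, and $Z(x,y)$ meets the interior of every such path.

Call a pair of distinct vertices *heavy* if it has at least $2kt$ common neighbours. We claim that
$$\text{at most }Nd^{1+o(1)}\text{ paths of length two have a heavy pair of ends.} \tag{5}$$
Fix $x$, let $Y$ be the set of its heavy partners, and consider the bipartite adjacency graph between disjoint copies of $N_G(x)$ and $Y$. It has at least $2kt|Y|$ edges. If it also had at least $2kt\deg(x)$ edges, it would contain a subgraph of minimum degree at least $kt$. There we could greedily find $t$ paths of length $k-1$ that start at a common vertex, are otherwise disjoint in $G$, and end in $N_G(x)$. Together with $x$ they would form $\theta_{k,t}$. Summing over $x$ proves (5).

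### 3.2 Dimension

Take a nonprincipal ultraproduct of the graphs $G$, with relations for adjacency, heaviness and $v\in Z(x,y)$. For a definable set $X$, let $\delta(X)$ be the ultralimit of $\log|X|/\log d$. For finite tuples $a,c$, let $\delta(a/c)$ be the infimum of $\delta(X)$ over the $c$-definable sets $X$ containing $a$. Write $\delta(a)$ when $c$ is empty.

This is Hrushovski's coarse pseudofinite dimension. After adding countably many relations to the language, it has the following standard properties ([H, §2]; see also [BB, §2]).

- **(D1)** $\delta(a/c)$ depends only on the type of $(a,c)$. Moreover, $0\le\delta(a/bc)\le\delta(a/c)$ and $\delta(ab/c)=\delta(a/bc)+\delta(b/c)$.
- **(D2)** Every nonempty set $X$ definable without parameters contains some $a$ with $\delta(a)=\delta(X)$.
- **(D3)** Given $a,b,c$, there is $a'$ with the same type as $a$ over $c$ and $\delta(a'/bc)=\delta(a/c)$. By (D1), the corresponding equality then holds for every subtuple.

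Write $\operatorname{cl}(c)=\{v:\delta(v/c)=0\}$. By (D1) this is a closure operator, and replacing a tuple by another with the same closure changes no dimensions.

Let $\kappa\le k$ be the dimension of the vertex set. Adjacent vertices satisfy $\delta(u/v)\le1$, so a walk $v_0\dots v_j$ has dimension at most $\kappa+j$. Call the walk *generic* if equality holds. Subwalks and reversals of generic walks are generic. In a generic walk $\delta(v_i/v_0\dots v_{i-1})=1$ for $i\ge1$, so the walk is a path.

An *ear* is a path $u_0\dots u_e$, with $e\ge2$, having no internal vertex in $\operatorname{cl}(u_0u_e)$. Since $Z(x,y)\subseteq\operatorname{cl}(xy)$,
$$\text{there is no ear of length }k. \tag{6}$$
By (D3) we can *refresh* an ear: keep its ends and length, while moving its interior outside the closure of any given finite tuple.

### 3.3 The structure of ears

**Lemma 5.** An ear $u_0\dots u_e$ with $e\le k$ satisfies $u_e\in\operatorname{cl}(u_0u_{e-1})$ and $u_0\in\operatorname{cl}(u_1u_e)$.

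*Proof.* Put $w=u_{e-1}$ and suppose $u_e\notin\operatorname{cl}(u_0w)$. Refresh the ear away from $\operatorname{cl}(u_0u_ew)$, and append $w$. This gives an ear of length $e+1$. It again violates the first assertion, since $w\notin\operatorname{cl}(u_0u_e)$. Iterating contradicts (6). The second assertion is symmetric. ∎

**Lemma 6.** A generic path $v_0\dots v_j$ with $j\le k$ lies in $\operatorname{cl}(v_0v_j)$, so $\delta(v_0v_j)=\kappa+j$. Every walk $w_0\dots w_j$ with the same ends is generic, and $v_a=w_b$ implies $a=b$.

*Proof.* If the first assertion fails, some segment $v_a\dots v_b$ between consecutive members of $\operatorname{cl}(v_0v_j)$ is an ear. Lemma 5 then contradicts $\delta(v_b/v_av_{b-1})=1$. The second walk is generic because its ends already have dimension $\kappa+j$. Finally, $v_a=w_b$ gives $\kappa+a=\delta(v_0v_a)=\kappa+b$. ∎

Call an ear $E=u_0\dots u_e$ *tight* if
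$$e\le k,\qquad \delta(E)=\kappa+e-1,\qquad \delta(u_0u_e)=\kappa+e-2.$$
By Lemma 5, every proper subpath of a tight ear is generic. By Lemma 6, it follows that
$$E\subseteq\operatorname{cl}(u_0u_iu_e)\qquad\text{for every }0<i<e. \tag{7}$$

**Lemma 7.** Let $s_0\dots s_l$ be generic, with $1\le l<k$. Let $y$ be a neighbour of $s_l$, not on this path, with $\delta(s_l/s_0y)=1$. Then $s_i\dots s_ly$ is a tight ear for some $i<l$.

*Proof.* Take the largest $i$ with $s_i\in\operatorname{cl}(s_0y)$. Then $i<l$, and $E=s_i\dots s_ly$ is an ear of length at most $k$. Lemma 5 gives $y\in\operatorname{cl}(s_is_l)$, so $\delta(E)=\kappa+l-i$. Lemma 6 gives $\delta(E/s_iy)=\delta(s_l/s_iy)$. This is at most $1$ by adjacency, and at least $\delta(s_l/s_0y)=1$. ∎

**Lemma 8.** Every tight ear has length two.

*Proof.* Suppose first that $u_0\dots u_e$ is tight with $e\ge4$ even. Write $z=u_0$ and $(y',v,y)=(u_{e-2},u_{e-1},u_e)$. By the definition of an ear, $v,y'\notin\operatorname{cl}(zy)$. By genericity, $v\notin\operatorname{cl}(zy')$. Since $v\in\operatorname{cl}(yy')$ by Lemma 6, also $y\notin\operatorname{cl}(zy')$.

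Any ear from $z$ to $y$ can therefore be refreshed and extended by $v,y'$ to an ear from $z$ to $y'$. The same holds with $y$ and $y'$ exchanged. Repeating this gives an ear of length $k$, contradicting (6).

Now suppose a tight ear of length at least three exists, and take a shortest one. Its length $e$ is odd, so $e<k$. By (D3), take an independent copy of it over its ends. The two ears form a cycle $(c_p)_{p\in\mathbb Z/2e}$ of dimension $\kappa+e$. Write $C_p=c_p\dots c_{p+e}$, so that $C_0$ and $C_e$ are tight ears.

Assume $C_p$ and $C_{p+e}$ are tight ears. The closure of $C_{p+1}$ contains $c_p$ by Lemma 5, and then contains $C_{p+e}$ by (7). So $C_{p+1}$ has dimension $\kappa+e$ and is generic. Likewise $C_{p+e+1}$ is generic, which gives
$$\delta(c_{p+e+1}/c_{p+1}c_{p+e+2})=1.$$

Apply Lemma 7 to $C_{p+1}$ with $y=c_{p+e+2}$. We get a tight ear along the cycle, ending at $y$, of length between $2$ and $e+1$. Its length is not $2$, because $c_{p+e}c_{p+e+1}c_{p+e+2}$ is a proper subpath of $C_{p+e}$ and so is generic. Its length is not $e+1$, by the even case. By minimality its length is $e$.

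Thus $C_{p+2}$ is a tight ear, and symmetrically so is $C_{p+e+2}$. Since $e$ is odd, induction shows that every $C_p$ is a tight ear. But $C_1$ is generic, a contradiction. ∎

**Lemma 9.** For $3\le j<k$, no two generic paths of length $j$ with the same ends are internally disjoint.

*Proof.* Suppose $v_0\dots v_j$ and $w_0\dots w_j$ are such paths. By Lemmas 7 and 8, $w_{j-1}v_jv_{j-1}$ is a tight ear. Hence $\delta(v_{j-1}w_{j-1})=\kappa$. This and the symmetric argument give
$$\operatorname{cl}(v_{j-1})=\operatorname{cl}(w_{j-1}),\qquad \operatorname{cl}(v_1)=\operatorname{cl}(w_1).$$

The set $F=\operatorname{cl}(v_0\dots v_{j-2})$ therefore contains $w_1$ but none of $v_{j-1},w_{j-1},v_j$. Let $i\in[1,j-2]$ be largest with $w_i\in F$. Write
$$r_0\dots r_m=w_i\dots w_{j-1},\qquad x=r_0,\qquad y=v_{j-2}.$$
Then $r_0\dots r_mv_jv_{j-1}y$ is an ear of length $m+3\le j+1\le k$. Since $\operatorname{cl}(r_m)=\operatorname{cl}(v_{j-1})$, Lemma 5 gives
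$$y\in\operatorname{cl}(xr_m),\qquad x\in\operatorname{cl}(r_1y). \tag{8}$$
Since $x,y\in F$ and $v_{j-1}$ is adjacent to $y$, we also have
$$\delta(r_m/xy)=1,\qquad \delta(r_m/y)\le1,\qquad\delta(y/r_m)\le1. \tag{9}$$

*Case $m=1$.* By (8) and (9), $\delta(xy)=\kappa$, so $\operatorname{cl}(v_{j-2})=\operatorname{cl}(w_{j-2})$. The pairs $\{v_{j-1},w_{j-1}\}$ and $\{v_{j-2},w_{j-2}\}$ are joined by a matching, and each avoids the closure of the other. So an ear whose ends form one pair can be refreshed and extended at both ends to an ear whose ends form the other. Starting from $w_{j-1}v_jv_{j-1}$, we get ears of all even lengths, contradicting (6).

*Case $m\ge2$.* We first show that $r_m\in\operatorname{cl}(r_1y)$. Suppose not. Then $v_{j-1}\notin\operatorname{cl}(r_1y)$ as well. By Lemma 6,
$$r_1\in\operatorname{cl}(w_0w_{j-1})=\operatorname{cl}(v_0v_{j-1}),$$
so $\operatorname{cl}(r_1y)\subseteq\operatorname{cl}(v_0\dots v_{j-1})$, which does not contain $v_j$. Hence $r_a\dots r_mv_jv_{j-1}y$ is an ear for some $1\le a<m$. Lemma 5 gives $y\in\operatorname{cl}(r_ar_m)$. Then (8) gives $x\in\operatorname{cl}(r_1\dots r_m)$, contradicting genericity.

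It now follows from (9) that $\delta(r_1/xy)=1$. Since $r_1\in\operatorname{cl}(xr_2)$, also $\delta(r_2/xy)\ge1$.

By (D3), take a copy $r_1'\dots r_m'$ of $r_1\dots r_m$ over $xy$, independent of the original. Then
$$S=r_m\dots r_1\,x\,r_1'$$
is generic of length $m+1<k$, and $r_2'$ is a neighbour of $r_1'$ outside $S$. Lemma 6 gives $\delta(r_mr_1')=\kappa+m+1$, whereas (9) gives
$$\delta(r_mr_2')\le\delta(r_2'\dots r_m'\,y\,r_m)\le\kappa+(m-2)+1+1.$$
Thus $\delta(r_1'/r_mr_2')=1$. Lemmas 7 and 8, applied to $S$ and $r_2'$, show that $xr_1'r_2'$ is an ear. But this path is generic, contradicting Lemma 6. ∎

### 3.4 Counting

Call a walk $P=v_0\dots v_k$ *good* if it is a path and satisfies the following conditions.

1. Every $k$-path with the same ends that shares an internal vertex with $P$ differs from $P$ in no two consecutive positions.
2. No pair $\{v_{i-1},v_{i+1}\}$ is heavy.
3. At least one of $\{v_0,v_2\}$ and $\{v_1,v_3\}$ has exactly one common neighbour.

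Every generic $k$-walk is good. For condition 1, Lemma 6 shows that the other path is generic and that the two paths meet only in equal positions. Now apply Lemma 9 between consecutive meetings. Condition 2 follows from (5). If condition 3 failed, we would have walks $v_0v_1'v_2v_3$ and $v_0v_1v_2'v_3$ with $v_1'\ne v_1$ and $v_2'\ne v_2$. By Lemma 6 they are generic and internally disjoint, contradicting Lemma 9.

Goodness is definable without parameters. By (D2), the set of bad walks is empty or has dimension less than $\kappa+k$. Returning to the finite graphs and passing to a subsequence, only $o(Nd^k)$ walks are bad.

Consider the stationary random walk of length $k$ in $G$. Each individual walk has probability at most $1/(Nd^k)$, so the random walk is good with probability $1-o(1)$. By stationarity, the two events in condition 3 are equally likely. Let $\mathcal W$ be the set of good walks in which $v_0,v_2$ have exactly one common neighbour. Then $\mathcal W$ has probability at least $\frac12-o(1)$, and (4) gives
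$$|\mathcal W|\ge(\tfrac12-o(1))Nd^k\ge(\tfrac12-o(1))N^2(4kt)^{k/2}. \tag{10}$$

For each ordered pair of ends, choose a maximal internally disjoint family in $\mathcal W$. It has fewer than $t$ members. Every $Q\in\mathcal W$ with these ends shares an internal vertex with some member $P=v_0\dots v_k$.

By condition 1, if $Q$ differs from $P$ in position $i$, then its $i$th vertex is a common neighbour of $v_{i-1}$ and $v_{i+1}$. In particular, $Q$ agrees with $P$ in position $1$. In each of the $k/2-1$ pairs of positions $\{2,3\},\dots,\{k-2,k-1\}$, at most one vertex changes. By condition 2, each pair gives at most $4kt$ possibilities. Hence
$$|\mathcal W|\le N^2\,t\,(4kt)^{k/2-1}.$$
This contradicts (10) and proves Theorem 2. ∎

## 4. Proof of Theorem 3

We clone the vertices on one side of an unbalanced bipartite graph. One-sided cloning was used for even cycles by Lazebnik, Ustimenko and Woldar, and Bukh and Tait cloned both sides for odd $k$.

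A *link* is a path, or a cycle regarded as joining one of its vertices to itself.

**Lemma 10.** Let $k\ge4$ be even and let $H$ be bipartite with parts $A,B$. Suppose that any two vertices, possibly equal, are joined by at most $R$ links of length at most $k$. Suppose also that distinct vertices of $B$ have at most $C$ common neighbours, where $C\ge2$. Then replacing each vertex of $A$ by $M$ clones gives a graph that is $\theta_{k,t}$-free for all $t>R+CM$.

*Proof.* Take a family of internally disjoint $k$-paths with common ends, and let $x,y$ be the projections of these ends to $H$. They lie on the same side. If they lie in $A$, put $Z=\{x,y\}$. Otherwise let $Z$ be their common neighbourhood. At most $CM$ of the paths use a clone of a vertex of $Z$ internally.

The interior of any other path projects to a walk that avoids $x,y$ and has distinct ends. Erasing loops and adding $x,y$ gives a link with an internal vertex in $B$. Vertices of $B$ are not cloned, so different paths give different links. ∎

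**Proof of (a).** We choose small constants $\gamma=\gamma(k)$ and then $\eta=\eta(\gamma)$. Put $N=\lfloor n/2\rfloor$ and $M=\lfloor\gamma t\rfloor$. Let $H$ be the random bipartite graph with $|A|=\lfloor N/M\rfloor$, $|B|=N$ and edge probability $\eta\sqrt M\,N^{1/k-1}$.

A link of length $j\ge2$ has at least $j/2-1$ internal vertices in $A$. So the expected number of such links with given ends is
$$\mu_j\le\eta MN^{j/k-1}.$$
The probability that there are $s$ internally disjoint ones is at most $\mu_j^s/s!$.

For $j<k$ we have $\mu_j\le n^{-1/(2k)}$, so this probability is at most $n^{-3}$ for $s=s_j:=6k$. For $j=k$ and $s=s_k:=M$, it is at most $(e\eta)^M\le n^{-3}$, since $M\ge\frac\gamma2\log n$ and $\eta$ is small. By the union bound and concentration of the edge count, we can fix $H$ with none of these families and with at least half the expected number of edges.

Let $p_j$ be the largest number of $j$-links with given ends. Every such link meets the interior of a maximal internally disjoint family, so
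$$p_1\le1,\qquad p_j\le k^2s_j\max_{0<i<j}p_ip_{j-i}.$$
Hence $p_j=O_k(1)$ for $j<k$ and $p_k=O_k(M)$, with constants independent of $\gamma$ and $\eta$.

For small $\gamma$, Lemma 10 shows that the cloned graph is $\theta_{k,t}$-free. It has at most $n$ vertices and $\Omega_k(\sqrt t\,n^{1+1/k})$ edges. ∎

**Proof of (b).** We use an unbalanced version of Conlon's construction, which is based on Bukh's random algebraic method. Let $A=\mathbb F_q^k$, and let $B$ be the disjoint union of $M$ copies $B_1,\dots,B_M$ of $\mathbb F_q^k$. Join $a\in A$ to $b\in B_\alpha$ when
$$f_{\alpha,1}(a,b)=\dots=f_{\alpha,k-1}(a,b)=0,$$
where the $f_{\alpha,i}$ are independent, uniformly random polynomials of degree at most $2k^2$. For large $q$, any $2k^2$ potential edges appear independently, each with probability $q^{1-k}$ [C, Lemma 2].

Fix two ends, a length at most $k$, and which of $A,B_1,\dots,B_M$ contains each internal vertex. Let $S$ be the set of corresponding links. In a sequence of such links, one that adds $a\ge1$ new vertices adds at least $a+1\ge ka/(k-1)$ new edges. Therefore $\mathbb E|S|^{2k}=O_k(1)$.

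The set $S$ consists of the $\mathbb F_q$-points of a difference of two varieties whose complexity is bounded in terms of $k$ alone. For such a set and large $q$, either $|S|\le C_k$ or $|S|\ge q/2$ ([C, §3]; stated in this generality in [BC]). Markov's inequality gives $\mathbb P(|S|>C_k)=O_k(q^{-2k})$.

The expected number of offending pairs of ends is thus $O_{k,M}(1)$. Deleting one vertex from each loses $O_{k,M}(q^k)$ edges in expectation. A link of length at most $k$ has at most $k/2$ internal vertices in $B$. So we obtain a graph with at least $(1-o(1))Mq^{k+1}$ edges that satisfies the hypotheses of Lemma 10 with $R=O_k(M^{k/2})$ and $C=O_k(1)$.

The cloned graph has at most $2Mq^k$ vertices and at least $(1-o(1))M^2q^{k+1}$ edges. When $t$ is large in terms of $k$, it is $\theta_{k,t}$-free for some $M=\Theta_k(t^{2/k})$. Choosing $q$ by Bertrand's postulate gives
$$\mathrm{ex}(n,\theta_{k,t})=\Omega_k\big(M^{1-1/k}n^{1+1/k}\big)=\Omega_k\big(t^{2(k-1)/k^2}n^{1+1/k}\big).$$
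Theorem 1 covers the remaining bounded range of $t>2^{k/2}$. ∎
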